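\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tp}{^{\mathsf T}}

\begin{document}

\title[Triple correlations for flat 3-tori]{Triples of values of ternary quadratic forms and the Berry--Tabor conjecture for flat 3-tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
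According to the Berry--Tabor conjecture, the eigenvalues of a generic flat torus are locally distributed like independent random points. We prove that the triple correlation is Poissonian for almost every flat torus of dimension three, with any fixed Aharonov--Bohm flux. The exceptional tori form a set of positive Hausdorff codimension. The corresponding theorem of VanderKam requires dimension at least six. As a consequence, the proportion of level spacings below $s$ is $s+O(s^2)$, in agreement with the exponential law. Dimension three is critical for the problem: the variance of the counting function is governed by lattice points near a variety of codimension three, and a volume estimate yields no saving at all. We obtain a power saving by linearising the variety on small cubes and then exchanging the roles of the two triples that occur in the variance.
\end{abstract}

\maketitle

\section{Introduction}

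\subsection{The Berry--Tabor conjecture}

Berry and Tabor \cite{BT} predicted that the energy levels of a generic integrable system have the local statistics of a Poisson process. Most rigorous results on flat tori concern the pair correlation. This paper treats the next statistic, the triple correlation, in dimension three.

Let $\cP$ be the six-dimensional cone of positive definite ternary quadratic forms, which we identify with symmetric matrices. Fix $\alpha\in\R^3$ and put $\Lambda=\Z^3+\alpha$. Up to the factor $4\pi^2$, the numbers
\begin{equation}
Q(m),\qquad m\in\Lambda,
\end{equation}
are the Laplace eigenvalues of a flat $3$-torus threaded by the flux $\alpha$, and every flat $3$-torus arises from some $Q\in\cP$. The ordinary Laplacian corresponds to $\alpha=0$.

If $2\alpha\in\Z^3$, the spectrum has the symmetry $m\mapsto-m$. In that case we keep one vector from each pair $\pm m$ and set $\nu=2$. Otherwise we set $\nu=1$. Write the resulting values as $\lambda_1\le\lambda_2\le\cdots$. By Weyl's law, the sequence
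\begin{equation}\label{eq:unfold}
\xi_j=c_Q\lambda_j^{3/2},\qquad c_Q=\frac{4\pi}{3\nu\sqrt{\det Q}},
\end{equation}
has mean spacing one. For a bounded Borel set $\cA\subset\R^{k-1}$ let
\begin{equation}
\cR^{(k)}_T(\cA)=\#\big\{(j_1,\dots,j_k)\text{ distinct}:\ \xi_{j_k}<T,\ (\xi_{j_i}-\xi_{j_k})_{i<k}\in\cA\big\}.
\end{equation}
The $k$-point correlation is called \emph{Poissonian} if $T^{-1}\cR_T^{(k)}(\cA)$ tends to the Lebesgue measure $|\cA|$ as $T\to\infty$, whenever $|\partial\cA|=0$.

\begin{thm}\label{thm:main}
There is an absolute constant $\kappa>0$ with the following property. For every $\alpha\in\R^3$, and for all $Q\in\cP$ outside a set of Hausdorff dimension at most $6-\kappa$, the pair correlation and the triple correlation of the sequence \eqref{eq:unfold} are Poissonian. In particular this holds for Lebesgue almost every flat $3$-torus.
\end{thm}

The pair correlation bounds the number of small gaps from above. The triple correlation supplies a matching lower bound, and so determines the behaviour of the gap distribution at the origin.

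\begin{cor}\label{cor:gaps}
Let $Q$ be as in Theorem \ref{thm:main}, and let $G_N(s)$ be the proportion of $j\le N$ with $\xi_{j+1}-\xi_j\le s$. Then for every $s>0$,
\[
s-\tfrac12s^2\le\liminf_{N\to\infty}G_N(s)\le\limsup_{N\to\infty}G_N(s)\le s .
\]
\end{cor}

The metric theory of this problem begins with Sarnak \cite{Sarnak}, who proved that the pair correlation is Poissonian for almost every flat $2$-torus. VanderKam \cite{VK1,VK2} did the same in dimensions $d\ge4$, and in \cite{VK3} he obtained the $k$-point correlation for $d\geq 2k$. This last paper is the closest predecessor of Theorem \ref{thm:main}; for $k=3$ it needs $d\ge6$. Blomer and Li \cite{BL} studied random diagonal forms, and proved Poissonian correlations of any given order when the number of variables is large enough. In dimension two, Aistleitner, Blomer and Radziwi\l\l\ \cite{ABR} evaluated the triple correlation on average over the tori.

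Under explicit Diophantine conditions, the pair correlation was found by Eskin, Margulis and Mozes \cite{EMM} for $2$-tori, by Marklof \cite{Marklof} for cubic tori with flux, and recently by Kim, Marklof and Welsh \cite{KMW} for three-dimensional boxes. The present work was prompted by \cite{KMW}, which draws attention to how little is known about higher correlations and gaps.

Our results fall short of the full conjecture in two ways. They do not show that the gap distribution converges. They are also metric: no particular torus is shown to satisfy Theorem \ref{thm:main}, and the rectangular tori of \cite{KMW}, which form a three-dimensional subset of $\cP$, are not covered.

\subsection{Simultaneous inequalities in shrinking intervals}

Throughout, $k\in\{2,3\}$. We regard a $k$-tuple of vectors as a $3\times k$ matrix $A=(m_1,\dots,m_k)$, and put
\[
D_Q(A)=\big(Q(m_i)-Q(m_k)\big)_{i<k}\in\R^{k-1}.
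\]
The values of $Q$ at vectors of length about $M$ have mean spacing about $M^{-1}$. For $F\in C_c^\infty((\R^3\setminus\{0\})^k)$ and $\psi\in C_c^\infty(\R^{k-1})$ we therefore consider
\begin{equation}
\cN_M(F,\psi;Q)=\sum_{\substack{A\in\Lambda^k\\ m_i\ne\pm m_j\ (i\neq j)}}F(M^{-1}A)\,\psi\big(MD_Q(A)\big).
\end{equation}
The map $D_Q$ is a submersion on the support of $F$. Hence the push-forward of $F(a)\dd a$ under $D_Q$ has a smooth density, whose value at the origin we denote by $I_F(Q)$.

\begin{thm}\label{thm:count}
There is an absolute constant $\tau>0$ such that, for every compact $\cK\subset\cP$ and all $M\geq1$,
\begin{equation}\label{eq:count}
\int_\cK\Big|M^{-3}\cN_M(F,\psi;Q)-I_F(Q)\int\psi\Big|\dd Q\ll_{\alpha,\cK,F,\psi}M^{-\tau}.
\end{equation}
\end{thm}

We deduce Theorem \ref{thm:main} from this in Section \ref{sec:unfold}. As in \cite{Sarnak,VK3}, the main step is a variance estimate. We apply it only after the nearly degenerate tuples have been removed by a first moment bound, which is why \eqref{eq:count} is stated in $L^1$.

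\subsection{Resonant pairs}

Let $\Sym$ be the space of real symmetric $3\times3$ matrices, and let $\fa$ be the space of diagonal $k\times k$ matrices of trace zero. All matrix spaces carry the Frobenius norm. As a function of $Q$, the term of $\cN_M$ indexed by $A=Ma$ has its Fourier transform supported on the subspace $a\fa a\tp\subset\Sym$. Two terms are correlated when their subspaces nearly intersect. To measure this, define the linear map
\begin{equation}
T_{a,a'}:\fa\to\Sym/a\fa a\tp,\qquad X\mapsto a'X{a'}\tp,
\end{equation}
and let $s_1\ge\dots\ge s_{k-1}$ be its singular values. The contribution of the pair $(a,a')$ to the variance will be bounded by
\begin{equation}\label{eq:J}
\cJ(a,a')=\min\Big(1,\frac{1}{M^{1/2}s_{k-1}}\Big)\prod_{i<k}\min\Big(M^3,\frac1{s_i}\Big).
\end{equation}

Fix a ball in the space of $3\times k$ matrices, centred at the origin, whose interior contains the support of $F$. Given $M^{-1/10}\le\sigma\le\frac12$, we call a matrix in this ball \emph{regular} if all of its $k$ singular values are at least $\sigma$.

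\begin{thm}\label{thm:res}
There is an absolute constant $C$ such that
\begin{equation}
M^{-6k}\sum_{\substack{a,a'\in M^{-1}\Lambda^k\\ \mathrm{regular}}}\cJ(a,a')\ll\sigma^{-C}M^{-3/400}.
\end{equation}
\end{thm}

The case $k=2$ is easy. For $k=3$, the equation $s_2=0$ defines a variety of codimension three. Comparing lattice points with volume shows that a proportion $O(M^{-3})$ of all pairs lie close to it. Such a pair has weight about $M^3$, so this argument only bounds the variance by the square of the mean.

The saving is found in Section \ref{sec:lattice}. On a small cube the variety is almost flat. Either the nearby lattice points fail to span it, and then there are few of them, or its tangent space is almost rational. Since the variety is a cone, the second alternative forces $a'$ itself to satisfy an approximate linear relation with small integer coefficients. That condition does not involve $a$, so we can fix $a'$ and count $a$ instead. The use of small cubes and integer determinants is borrowed from the determinant method of Swinnerton-Dyer \cite{SD} and Bombieri and Pila \cite{BP}.

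\section{Preliminaries}

\subsection{Notation}

We write $\e(z)=\exp(2\pi\mathrm iz)$ and assume that $M$ is large. Implied constants may depend on $\alpha$, $\cK$, $F$ and $\psi$. The notation $U\lesssim V$ means that $U\ll\sigma^{-C}V$ for an absolute constant $C$, and $O_*(V)$ denotes a quantity of size $\lesssim V$. Estimates of this form are unaffected if, in the definition of a regular matrix, we halve $\sigma$ and double the radius of the ball. We use this without comment when passing from a lattice point to a small cube around it.

If $a$ is regular, then
\begin{equation}\label{eq:inj}
\sigma^2\|X\|\le\|aXa\tp\|\ll\|X\|\qquad(X\in\fa).
\end{equation}
The map $T_{a,a'}$ is bounded. For fixed $a$ it is a Lipschitz function of $a'$, uniformly in $a$, and so are its singular values. For regular $a$ and $a'$ we also have
\begin{equation}\label{eq:symm}
s_{k-1}(a',a)\lesssim s_{k-1}(a,a').
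\end{equation}
Indeed, put $s=s_{k-1}(a,a')$ and choose $X,X'\in\fa$ with $\|X'\|=1$ and $\|a'X'{a'}\tp-aXa\tp\|=s$. If $s\le\sigma^2/2$, then \eqref{eq:inj} gives $\|X\|\gg\sigma^2$, and \eqref{eq:symm} follows. If $s>\sigma^2/2$, then \eqref{eq:symm} is trivial.

\subsection{Ellipsoids through given points}

For $a=(a_1,\dots,a_k)$ put
\[
\delta_{ij}=\min(|a_i-a_j|,|a_i+a_j|),\qquad \omega(a)=\prod_{i<j}\delta_{ij}^{-1}.
\]
If $A=Ma$ occurs in $\cN_M$, then $\delta_{ij}\gg M^{-1}$ for all $i\ne j$.

\begin{lem}\label{lem:prob}
Suppose that $A=Ma$ occurs in $\cN_M$ and that $F(a)\neq0$. Then the set of $Q\in\cK$ with $\psi(MD_Q(A))\ne0$ has measure $O(M^{-3(k-1)}\omega(a))$.
\end{lem}

\begin{proof}
Let $v_i=a_ia_i\tp$. Then $\|v_i-v_j\|\asymp|a_i-a_j||a_i+a_j|\asymp\delta_{ij}$. The forms in question satisfy
\[
\tr\big(Q(v_i-v_k)\big)\ll M^{-3}\qquad(i<k).
\]
This proves the lemma for $k=2$. For $k=3$ it suffices to show that, if such a form $Q$ exists, then the triangle $v_1v_2v_3$ has area $\gg\delta_{12}\delta_{13}\delta_{23}$.

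After a linear change of variables of bounded distortion we may assume that $Q$ is the identity, so that $\|v_i\|=Q(a_i)$. Moving $v_1$ and $v_2$ by $O(M^{-3})$ then places all three vertices on a sphere of bounded radius. The side lengths remain comparable to the $\delta_{ij}$. The area of a triangle is the product of its sides divided by four times its circumradius, so the new triangle has area $\gg\delta_{12}\delta_{13}\delta_{23}$. The perturbation changes the area by $O(M^{-3}\max\delta_{ij})$. This is negligible, since $\delta_{12}\delta_{13}\delta_{23}\gg M^{-2}\max\delta_{ij}$.
\end{proof}

\section{Asymptotics of $\cN_M(F,\psi;Q)$}

In this section we assume Theorem \ref{thm:res} and prove the other results of the introduction. For $R\ge1$ put
\begin{equation}
S_R(Q)=M^{-3k}\sum_{\substack{a\in M^{-1}\Lambda^k\\ \mathrm{regular}}}F(a)\,R^{k-1}\psi\big(RD_Q(a)\big).
\end{equation}
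Thus $S_{M^3}$ is the contribution of the regular tuples to $M^{-3}\cN_M$. We will compare it with $S_{M^{1/2}}$, which is a Riemann sum.

\subsection{Irregular tuples}

If $a$ is in the support of $F$ and is not regular, then one of its columns lies within $O(\sigma)$ of the span of the others. There are therefore $O(\sigma M^{3k})$ such points in $M^{-1}\Lambda^k$.

Next, summing over the tuples that occur in $\cN_M$ with $F(a)\ne0$, we have
\begin{equation}\label{eq:omega}
M^{-3k}\sum_a\omega(a)^{4/3}\ll1.
\end{equation}
To see this for $k=3$, note that the $\delta_{ij}$ obey the triangle inequality, so the two largest are comparable. Let these be of size $\delta'$, and let the smallest be of size $\delta\gg M^{-1}$. There are $O(M^9\delta^3\delta'^3)$ such tuples, and they contribute
\[
\ll\delta^3\delta'^3(\delta\delta'^2)^{-4/3}=\delta^{5/3}\delta'^{1/3}.
\]
This is summable over dyadic $\delta,\delta'\ll1$. For $k=2$ the dyadic contribution is $O(\delta^{5/3})$.

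Lemma \ref{lem:prob}, \eqref{eq:omega} and H\"older's inequality now give
\begin{equation}\label{eq:irr}
\int_\cK\big|M^{-3}\cN_M(F,\psi;Q)-S_{M^3}(Q)\big|\dd Q\ll\sigma^{1/4}.
\end{equation}

\subsection{Low frequencies}

Let $R=M^{1/2}$. The function $F(a)R^{k-1}\psi(RD_Q(a))$ has gradient $O(R^k)$, and the $O(M^{-1})$-neighbourhood of its support has volume $O(R^{1-k})$. Its Riemann sum over all of $M^{-1}\Lambda^k$ thus differs from its integral by $O(R/M)$. The integral equals $I_F(Q)\int\psi+O(R^{-1})$.

To discard the irregular points we use polar coordinates in each column. Near an irregular point the $k$ directions lie in a set of measure $O(\sigma)$. For fixed directions, the condition $D_Q(a)\ll R^{-1}$ confines the radii to a set of measure $O(R^{1-k})$. So the irregular points contribute $O(\sigma)$, and uniformly for $Q\in\cK$,
\begin{equation}\label{eq:low}
S_{M^{1/2}}(Q)=I_F(Q)\int\psi+O(\sigma).
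\end{equation}

\subsection{Remaining frequencies}

We use the first $k-1$ diagonal entries as coordinates on $\fa$. Then $X\cdot D_Q(a)=\tr(QaXa\tp)$, and Fourier inversion yields
\[
S_{M^3}(Q)-S_{M^{1/2}}(Q)=M^{-3k}\sum_{a\ \mathrm{regular}}F(a)\int_\fa W(X)\,\e\big(\tr(QaXa\tp)\big)\dd X,
\]
where
\begin{equation}\label{eq:W}
W(X)=\hat\psi(M^{-3}X)-\hat\psi(M^{-1/2}X)\ll\frac{\min(1,M^{-1/2}\|X\|)}{(1+M^{-3}\|X\|)^{10}}.
\end{equation}
We majorise the indicator function of $\cK$ by a non-negative Schwartz function on $\Sym$ and expand the square. This gives
\[
\int_\cK|S_{M^3}-S_{M^{1/2}}|^2\dd Q\ll M^{-6k}\sum_{a,a'\ \mathrm{regular}}\int_\fa\int_\fa\frac{|W(X')|\dd X\dd X'}{(1+\|aXa\tp-a'X'{a'}\tp\|)^{20}}.
\]
By \eqref{eq:inj}, the integral over $X$ is $\lesssim|W(X')|(1+\|T_{a,a'}X'\|)^{-10}$.

Let $y_i$ be the coordinates of $X'$ in an orthonormal basis of singular vectors of $T_{a,a'}$, and put $\ell_i=\min(M^3,s_i^{-1})$. By \eqref{eq:W},
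\[
|W(X')|(1+\|T_{a,a'}X'\|)^{-10}\ll\min(1,M^{-1/2}|y|)\prod_{i<k}(1+|y_i|/\ell_i)^{-5}.
\]
The integral of the right-hand side is $O(\cJ(a,a'))$. Theorem \ref{thm:res} therefore implies
\begin{equation}\label{eq:high}
\int_\cK|S_{M^3}-S_{M^{1/2}}|^2\dd Q\lesssim M^{-3/400}.
\end{equation}
Theorem \ref{thm:count} follows from \eqref{eq:irr}, \eqref{eq:low} and \eqref{eq:high} on taking $\sigma=M^{-\eta}$ with a small absolute constant $\eta>0$. \qed

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:unfold}

Fix a closed ball $\cK\subset\cP$, non-negative test functions $F$ and $\psi$, and $\epsilon>0$. Choose non-negative test functions $F^\pm$ and $\psi^\pm$ with the following two properties. First,
\[
F^-(a')\le F(a)\le F^+(a'),\qquad\psi^-(z')\le\psi(z)\le\psi^+(z')
\]
whenever $|a-a'|$ and $|z-z'|$ are sufficiently small. Second, the main terms $I_{F^\pm}\int\psi^\pm$ differ from $I_F\int\psi$ by less than $\epsilon$ on a neighbourhood of $\cK$.

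Let $M_j=(1+\rho)^j$ with $\rho>0$ small. If $M_j\le M\le M_{j+1}$, $Q\in\cK$ and $\|Q'-Q\|\le\rho M_j^{-3}$, then
\[
\cN_{M_j}(F^-,\psi^-;Q')\le\cN_M(F,\psi;Q)\le\cN_{M_j}(F^+,\psi^+;Q').
\]
Let $E_j$ be the set of $Q\in\cK$ such that
\[
\Big|M^{-3}\cN_M(F,\psi;Q)-I_F(Q)\int\psi\Big|>4\epsilon\quad\text{for some }M\in[M_j,M_{j+1}].
\]
If $\rho$ is small enough, then at every point $Q'$ within $\rho M_j^{-3}$ of $E_j$, one of the two quantities $M_j^{-3}\cN_{M_j}(F^\pm,\psi^\pm;Q')$ differs from its main term by more than $\epsilon$. By Theorem \ref{thm:count}, this neighbourhood of $E_j$ has measure $O_\epsilon(M_j^{-\tau})$. Hence $E_j$ is covered by $O_\epsilon(M_j^{18-\tau})$ balls of radius $M_j^{-3}$, and $\limsup_jE_j$ has Hausdorff dimension at most $6-\tau/3$.

We take the union of these sets over $k\in\{2,3\}$ and over suitable countable families of $\cK$, $\epsilon$, $F$ and $\psi$. For $Q$ outside this union, the measures
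\[
M^{-3}\sum_{\substack{A\in\Lambda^k\\ m_i\ne\pm m_j}}\delta_{(M^{-1}A,\,MD_Q(A))}
\]
converge vaguely on $(\R^3\setminus\{0\})^k\times\R^{k-1}$ to the measure given by $F\otimes\psi\mapsto I_F(Q)\int\psi$.

It remains to unfold. Put $r(t)=\frac32c_Qt^{1/2}$. The push-forward of Lebesgue measure under $Q$ is $\nu r(t)\dd t$. In the variables $t=Q(a_k)$ and $z=MD_Q(A)$, the limit measure is therefore $\nu^kr(t)^k\dd t\dd z$. Each tuple of distinct indices corresponds to $\nu^k$ matrices $A$. For $t\asymp1$ and bounded $z$ we have
\[
\xi_{j_k}=c_Qt^{3/2}M^3,\qquad(\xi_{j_i}-\xi_{j_k})_{i<k}=r(t)z+O(M^{-3}).
\]
With $u=c_Qt^{3/2}$ and $\zeta=r(t)z$ we find $r(t)^k\dd t\dd z=\dd u\dd\zeta$. Taking $M^3=T$, we conclude that
\[
\cR_T^{(k)}(\cA)-\cR_{T/2}^{(k)}(\cA)=\tfrac12T|\cA|+o(T)
\]
whenever $|\partial\cA|=0$. Summing over dyadic ranges proves the theorem, with $\kappa=\tau/3$. \qed

\begin{proof}[Proof of Corollary \ref{cor:gaps}]
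The number of $j$ with $\xi_j<T$ and $\xi_{j+1}-\xi_j\le s$ is at most $\cR_T^{(2)}([0,s])$. For the lower bound, let $n_j$ be the number of $i$ with $\xi_i-\xi_j\in(0,s]$. If $n_j\ge1$, then $\xi_{j+1}-\xi_j\le s$. Since $\mathbf 1_{n\ge1}\ge n-\frac12n(n-1)$ for all integers $n\geq0$, the number of such $j$ is at least
\[
\cR_T^{(2)}((0,s])-\tfrac12\cR_T^{(3)}((0,s]^2).
\]
Now apply Theorem \ref{thm:main} and Weyl's law.
\end{proof}

\section{Resonances}

In this section we prove Theorem \ref{thm:res}, assuming Proposition \ref{prop:lattice} below. Until Section \ref{sec:pairs} we take $k=3$.

For regular $a$ and $a'$ put $B=a^{-1}a'$, so that $\|B\|,\|B^{-1}\|\lesssim1$. The map $Y\mapsto a^{-1}Y(a^{-1})\tp$ identifies $\Sym/a\fa a\tp$ with $\Sym/\fa$, and distorts norms by a factor $O_*(1)$. Under this identification,
\[
T_{a,a'}X=BXB\tp\bmod\fa.
\]
The three off-diagonal entries and the trace are coordinates on the four-dimensional space $\Sym/\fa$.

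\subsection{Transversality}

\begin{lem}\label{lem:subm}
There is an absolute constant $C_0$ with the following property. Let $a,a'$ be regular, and let $X\in\fa$ be a unit vector such that $\|T_{a,a'}X\|$ is at most a sufficiently small multiple of $\sigma^{C_0}$. Then the derivative at $a'$ of the map $a'\mapsto T_{a,a'}X$ is surjective, and its four singular values are $\gtrsim1$.
\end{lem}

\begin{proof}
The matrix $Y=BXB\tp$ has norm $\gtrsim1$. By hypothesis $Y=Y_0+O_*(\sigma^{C_0})$ for some $Y_0=\operatorname{diag}(y_1,y_2,y_3)\in\fa$. If $C_0$ is large, then $\|Y_0\|\gtrsim1$.

The variation $B\mapsto B+EB$ changes $Y$, to first order, by $EY+YE\tp$. The matrix $EY_0+Y_0E\tp$ has off-diagonal entries and trace
\[
E_{pq}y_q+E_{qp}y_p\quad(p<q),\qquad 2\sum_pE_{pp}y_p.
\]
These four linear forms involve disjoint sets of entries of $E$. Since $y_1+y_2+y_3=0$, we have $\max(|y_p|,|y_q|)\gg\|Y_0\|$ for all $p\ne q$. Each of the forms therefore has norm $\gtrsim1$. Replacing $Y_0$ by $Y$ is a negligible perturbation when $C_0$ is large.
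\end{proof}

\begin{lem}\label{lem:full}
Let $a$ be regular. There are $O(1)$ lines in the space of $3\times3$ matrices, depending only on $a$, such that every regular $a'$ lies within $O_*(s_1(a,a'))$ of one of them.
\end{lem}

\begin{proof}
Put $\gamma=s_1(a,a')$. Let $b_i$ be the columns and $r_p$ the rows of $B=(b_{pi})$. Each difference $b_ib_i\tp-b_jb_j\tp$ lies within $O_*(\gamma)$ of $\fa$. Hence there are numbers $c_{pq}$ and $c$ such that, for all $i$,
\begin{equation}\label{eq:rows}
b_{pi}b_{qi}=c_{pq}+O_*(\gamma)\quad(p<q),\qquad|b_i|^2=c+O_*(\gamma).
\end{equation}
Each of the vectors $c_{12}r_3$, $c_{13}r_2$ and $c_{23}r_1$ is then equal to $(b_{1i}b_{2i}b_{3i})_i+O_*(\gamma)$. As $\|B^{-1}\|\lesssim1$, the rows are quantitatively independent, so $c_{pq}=O_*(\gamma)$ for all $p<q$.

Every column of $B$ has an entry of modulus $\gtrsim1$. By \eqref{eq:rows} its other two entries are $O_*(\gamma)$, and the three large entries have the same modulus up to $O_*(\gamma)$. So $B$ lies within $O_*(\gamma)$ of a multiple of a matrix whose columns are signed coordinate vectors. There are finitely many such matrices, and $a'=aB$.
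\end{proof}

\subsection{The volume estimate}

\begin{prop}\label{prop:vol}
Let $a$ be regular and let $0<\beta\le\gamma\ll1$. The set of regular $a'$ with $s_1\le\gamma$ and $s_2\le\beta$ has volume $\lesssim\gamma^4\beta^3$. If $\beta\ge M^{-1}$, it contains $\lesssim M^9\gamma^4\beta^3$ points of $M^{-1}\Lambda^3$.
\end{prop}

\begin{proof}
If $\beta\gg\sigma^{C_0}$, both claims are trivial. We may therefore assume that Lemma \ref{lem:subm} applies whenever $\|T_{a,a'}X\|\ll\beta$.

By Lemma \ref{lem:full}, the set is covered by $O(\gamma^{-1})$ cubes of side $O_*(\gamma)$. Choose a $\beta$-dense set of $O(\beta^{-1})$ unit vectors in the plane $\fa$. If $s_2\le\beta$, then $\|T_{a,a'}X\|\ll\beta$ for one of these vectors $X$.

Fix a cube and a vector $X$. By Lemma \ref{lem:subm}, at each point under consideration some $4\times4$ minor of the derivative of $a'\mapsto T_{a,a'}X$ has modulus $\gtrsim1$. Fix this minor too, and freeze the five entries of $a'$ that it does not involve. What remains is a quadratic map from $\R^4$ to $\R^4$. By B\'ezout's theorem, each value has at most $16$ non-singular preimages. The change of variables formula shows that the four free entries lie in a set of measure $\lesssim\beta^4$. The total volume is thus
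\[
\lesssim\gamma^{-1}\cdot\beta^{-1}\cdot\gamma^5\beta^4=\gamma^4\beta^3.
\]
The second claim follows by placing a cube of side $M^{-1}$ around each lattice point, since the $s_i$ vary by $O(M^{-1})$ on such a cube.
\end{proof}

\subsection{Proof of Theorem \ref{thm:res} for $k=3$}

We divide the pairs into five classes and bound the contribution of each to $M^{-18}\sum\cJ$. The parameters $\beta$ and $\gamma$ run over dyadic values between $M^{-1}$ and $O(1)$. In the first four cases we use Proposition \ref{prop:vol}.

\smallskip
(i) Suppose $s_2\geq M^{-1}$. The pairs with $s_1\asymp\gamma$ and $s_2\asymp\beta$ have $\cJ\ll M^{-1/2}\gamma^{-1}\beta^{-2}$, and contribute $\lesssim M^{-1/2}\gamma^3\beta$. The total is $\lesssim M^{-1/2}$.

\smallskip
(ii) Suppose $s_1\le M^{-1}$. Then $\cJ\le M^6$, and the contribution is $\lesssim M^6M^{-7}=M^{-1}$.

\smallskip
(iii) Suppose $M^{-2}<s_2<M^{-1}<s_1$. The pairs with $s_1\asymp\gamma$ have $\cJ\ll M^2\gamma^{-1}$, and contribute $\lesssim M^{-1}\gamma^3$. The total is $\lesssim M^{-1}$.

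\smallskip
(iv) Suppose $s_2\le M^{-2}$ and $M^{-1}<s_1<M^{-1/400}$. The pairs with $s_1\asymp\gamma$ have $\cJ\ll M^3\gamma^{-1}$, and contribute $\lesssim\gamma^3$. The total is $\lesssim M^{-3/400}$.

\smallskip
(v) Suppose $s_2\le M^{-2}$ and $s_1\ge M^{-1/400}$. Then $\cJ\le M^{3+1/400}$. By Proposition \ref{prop:lattice} there are $\lesssim M^{15-1/100}$ such pairs, so they contribute $\lesssim M^{-3/400}$. \qed

\subsection{Proof of Theorem \ref{thm:res} for $k=2$}\label{sec:pairs}

Put $u=a_1-a_2$ and $v=a_1+a_2$. Then $|u\wedge v|\gtrsim1$, and the line $a\fa a\tp$ is spanned by $U=\frac12(uv\tp+vu\tp)$.

The eigenvalues of $U$ are $0$ and $\mu_\pm=\frac12(u\cdot v\pm|u||v|)$. Since $\mu_+\mu_-=-\frac14|u\wedge v|^2$, they are separated by $\gtrsim1$. If $e_\pm$ are unit eigenvectors for $\mu_\pm$, then the lines $\R u$ and $\R v$ are spanned by $|\mu_+|^{1/2}e_+\pm|\mu_-|^{1/2}e_-$. So this unordered pair of lines is a Lipschitz function of the line $\R U$, with constant $O_*(1)$.

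Consequently, if $s_1(a,a')\le\beta$, then the vectors $a_1'\pm a_2'$ both lie within $O_*(\beta)$ of $\R u\cup\R v$. For $\beta\ge M^{-1}$ this leaves $\lesssim M^6\beta^4$ choices of $a'$. The pairs with $s_1\asymp\beta\geq M^{-1}$ therefore contribute $\lesssim M^{-1/2}\beta^2$, and those with $s_1\le M^{-1}$ contribute $\lesssim M^3M^{-4}$. The total is $\lesssim M^{-1/2}$. \qed

\section{Lattice points near the resonant variety}\label{sec:lattice}

We return to $k=3$. Proposition \ref{prop:vol} bounds the number of pairs in case (v) by $O_*(M^{15})$. It remains to improve on this.

\begin{prop}\label{prop:lattice}
The number of pairs of regular $a,a'\in M^{-1}\Lambda^3$ with
\begin{equation}\label{eq:res}
s_2(a,a')\le M^{-2},\qquad s_1(a,a')\ge M^{-1/400}
\end{equation}
is $\lesssim M^{15-1/100}$.
\end{prop}

Put
\[
H=M^{1/100},\qquad\gamma=M^{-1/400},\qquad\epsilon=\frac{H^2}{M\gamma}.
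\]
We identify $3\times3$ matrices with $\R^9$, and partition $\R^9$ into cubes of side $H$. For fixed $a$, we call $A'\in\Lambda^3$ \emph{resonant} if $a'=M^{-1}A'$ is regular and satisfies \eqref{eq:res}.

\subsection{Linearisation on a cube}

\begin{lem}\label{lem:cube}
Fix a regular $a$ and a cube of the partition. At least one of the following holds.
\begin{enumerate}
\item[(a)] The cube contains $O(H^5)$ resonant points.
\item[(b)] There is a non-zero $n\in\Z^9$ with $|n|\ll H^6$ such that $|n\cdot A'|\lesssim H^8\gamma^{-1}$ for every $A'$ in the cube.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that the cube contains a resonant point $A_0'=Ma_0'$. Put $T_0=T_{a,a_0'}$. Let $X_0,X_1$ be orthonormal singular vectors of $T_0$, with $\|T_0X_0\|\le M^{-2}$ and $\|T_0X_1\|\ge\gamma$. Define
\[
\Omega(\Delta)=\Delta X_0{a_0'}\tp+a_0'X_0\Delta\tp\bmod a\fa a\tp\qquad(\Delta\in\R^9).
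\]
If $M^{-2}\gg\sigma^{C_0}$, then $M\lesssim1$ and (b) is trivial. Otherwise Lemma \ref{lem:subm} shows that $\Omega$ is surjective, with singular values $\gtrsim1$. Hence
\[
V=\Omega^{-1}(\R\,T_0X_1)
\]
is a subspace of dimension six. Since $\Omega(a_0')=2T_0X_0$, we have
\begin{equation}\label{eq:cone}
\operatorname{dist}(a_0',V)\lesssim M^{-2}\le\epsilon.
\end{equation}

Let $A'=A_0'+\Delta$ be another resonant point of the cube. Then $\Delta\in\Z^9$ and $|\Delta|\ll H$. Put $T=T_{a,a'}$, and choose a unit vector $X=X_0\cos\phi+X_1\sin\phi$ with $\cos\phi\ge0$ and $\|TX\|\le M^{-2}$. As $\|T-T_0\|\ll H/M$, we have
\[
\gamma|\sin\phi|\le\|T_0X\|\ll H/M,
\]
and so $\|X-X_0\|\ll H/(M\gamma)$. Now expand
\[
TX=T_0X+M^{-1}\big(\Delta X{a_0'}\tp+a_0'X\Delta\tp\big)+M^{-2}\Delta X\Delta\tp\bmod a\fa a\tp.
\]
Multiplying by $M$, and replacing $X$ by $X_0$ in the middle term, we obtain
\[
\Omega(\Delta)=-M\sin\phi\;T_0X_1+O(\epsilon).
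\]
It follows that
\begin{equation}\label{eq:flat}
\operatorname{dist}(\Delta,V)\lesssim\epsilon.
\end{equation}

If the vectors $\Delta$ arising in this way span a space of dimension at most five, then (a) holds. Otherwise choose linearly independent $\Delta_1,\dots,\Delta_6$ among them. By \eqref{eq:cone} and \eqref{eq:flat}, the seven vectors $\Delta_1,\dots,\Delta_6,a_0'$ lie within $O_*(\epsilon)$ of the six-dimensional space $V$. They have length $O(H)$, so
\[
|\Delta_1\wedge\dots\wedge\Delta_6\wedge a_0'|\lesssim H^6\epsilon.
\]
Select six coordinates on which the $\Delta_i$ have non-zero determinant, and any seventh coordinate. The corresponding $7\times7$ minor has the form $n\cdot a_0'$, where $n\in\Z^9$ is non-zero and $|n|\ll H^6$. Thus
\[
|n\cdot A_0'|\lesssim MH^6\epsilon=H^8\gamma^{-1}.
\]
Since $n\cdot A'$ varies by $O(H^7)$ on the cube, (b) holds.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lattice}}

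Fix $a$. If a cube contains a resonant point, then $s_2\ll H/M$ throughout the cube. By Proposition \ref{prop:vol}, the union of these cubes has volume $\lesssim M^9(H/M)^3$, so there are $\lesssim(M/H)^6$ of them. The cubes satisfying (a) therefore contain $\lesssim M^6/H$ resonant points in all. Summing over $a$, they account for
\[
\lesssim M^{15}H^{-1}=M^{15-1/100}
\]
pairs.

For every remaining pair, $A'$ satisfies the inequality in (b) for one of $O(H^{54})$ vectors $n$. Each non-zero integer vector $n$ allows $\lesssim M^8H^8\gamma^{-1}$ points $A'\in\Lambda^3$ with $|A'|\ll M$. So $A'$ belongs to a set of cardinality
\[
\lesssim M^8H^{62}\gamma^{-1}\le M^{9-1/3},
\]
and this set does not depend on $a$.

Now fix $A'$ in this set. By \eqref{eq:symm}, every $a$ satisfying \eqref{eq:res} has $s_2(a',a)\lesssim M^{-2}$. Proposition \ref{prop:vol}, applied with $a$ and $a'$ interchanged, shows that there are $\lesssim M^6$ such $a$. The remaining pairs thus number $\lesssim M^{15-1/3}$. This proves Proposition \ref{prop:lattice}, and with it Theorem \ref{thm:res}. \qed

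\end{document}
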